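\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cn}{\mathcal N}
\newcommand{\cb}{\mathcal B}
\newcommand{\cl}{\mathcal L}
\newcommand{\ct}{\mathcal T}
\newcommand{\cc}{\mathcal C}
\newcommand{\cone}{\mathbf C}
\newcommand{\f}{\varphi}
\newcommand{\al}{\alpha}
\newcommand{\e}{\epsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Cor}{\operatorname{Cor}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\title{The modulus of statistical stability\\ of Viana maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how the density of the SRB measure of a Viana map depends on the map. Its modulus of continuity in the $L^1$-norm is $\exp(-c\sqrt{\log(1/\delta)})$. Except for the value of $c$, this cannot be improved on any open set of maps. In particular, the dependence is not H\"older.

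Regular observables behave much better. Their correlations decay exponentially and their averages are H\"older functions of the map. When the degree of the base is large enough, these averages are continuously differentiable and obey the linear response formula.
\end{abstract}

\section{Introduction}

The equations of a chaotic system are seldom known exactly, and its individual orbits cannot be followed for long. What one may hope to compute are time averages, and so it matters how much these are affected by an error in the equations. Here we study this question for a basic robust class of non-uniformly expanding maps with critical points.

The {\em basin\/} of an invariant probability $\mu$ is the set of points along whose orbits the time average of every continuous function equals its integral with respect to $\mu$. When the basin has positive Lebesgue measure, $\mu$ is called an {\em SRB measure}. {\em Statistical stability\/} means that this measure depends continuously on the map in the weak$^*$ topology. It is called {\em strong\/} when the density depends continuously on the map in the $L^1$-norm.

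Viana \cite{V} found an open set of maps of the cylinder that have a curve of critical points and two positive Lyapunov exponents almost everywhere. Their SRB measures were constructed by Alves \cite{A1}. Alves and Viana \cite{AV} gave a criterion for strong statistical stability and verified it for these maps, and Alves \cite{A2} later gave a criterion in terms of expansion and recurrence times. Both arguments rest on compactness and provide no rate. Moduli of continuity are known in other settings, for instance for piecewise expanding maps \cite{AE} and for maps with an indifferent fixed point \cite{Ga}. For unimodal maps the dependence is in general not Lipschitz, even along good parameters \cite{BBS}. Differentiability, or {\em linear response\/} \cite{R}, has been proved for some partially hyperbolic local diffeomorphisms \cite{Z,TZ} and for skew-products with contracting fibres \cite{AB}. None of these results covers Viana maps.

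The speed of mixing is closely related to stability. After the super-polynomial estimate of \cite{ALP}, Gou\"ezel \cite{Go} obtained the bound $e^{-c\sqrt n}$ for the correlations of Viana maps, which had been announced by Baladi and Gou\"ezel. As far as we know it is still the best bound for the SRB measure. The possibility of a faster rate is raised in \cite{L}, and exponential mixing was recently proved for the measure of maximal entropy \cite{DL}.

We show that the answers depend on the observables. Densely in the class, some periodic orbit meets the critical curve. Points that follow it for $n$ periods have measure at least $e^{-Cn}$, while their area is compressed by $e^{-cn^2}$. Bounded observables detect this, and it fixes the modulus of strong stability. H\"older observables are governed instead by the transversality between the many images of a horizontal curve.

\subsection{Statement of results}

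Let $q(x)=a_0-x^2$, with $a_0\in(1,2)$ such that $0$ is strictly pre-periodic and $q$ is topologically mixing on $[q^2(0),q(0)]$. The mixing assumption is implicit in \cite{AV}, where it is needed for Theorem~C. Fix a compact interval $I\ni0$ that $q$ maps into its interior. Let $S^1=\RR/\ZZ$ and $M=S^1\times I$, and denote area by $m$. Given a $C^\infty$ Morse function $b:S^1\to\RR$ and an integer $d\ge16$, put
$$
\f_\al(\theta,x)=\big(d\theta,\;a_0+\al b(\theta)-x^2\big).
$$
We assume throughout that {\em either $b(\theta)=\sin2\pi\theta$ and $d\ge16$ is arbitrary, or $b$ is arbitrary and $d$ is large enough in terms of $b$.} We fix a sufficiently small $\al>0$ and let $\cn$ be a sufficiently small open $C^3$ ball around $\f_\al$. Its elements, which need not be skew-products, are the {\em Viana maps}. Each $\f\in\cn$ has a unique SRB measure $\mu_\f=\rho_\f\,m$. We write
$$
\Cor_n(v,g)=\int v\cdot g\circ\f^n\,d\mu_\f-\int v\,d\mu_\f\int g\,d\mu_\f .
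$$

\begin{maintheorem}\label{t.A}
There are $C,c>0$ such that, for all distinct $\f,\psi\in\cn$,
$$
\|\rho_\f-\rho_\psi\|_1\le C\exp\Big(-c\sqrt{\log\big(1/\|\f-\psi\|_{C^0}\big)}\Big).
$$
\end{maintheorem}

This modulus is optimal in every open subset of $\cn$, even for smooth perturbations.

\begin{maintheorem}\label{t.B}
For every $\f$ in a dense subset of $\cn$ there is $C>0$ such that:
\begin{enumerate}
\item for every small $\delta>0$ there is $\psi\in\cn$ with $\|\f-\psi\|_{C^3}\le\delta$ and
$$\|\rho_\f-\rho_\psi\|_1\ge\exp\big(-C\sqrt{\log(1/\delta)}\big);$$
\item $\rho_\f\notin L^p(m)$ for every $p>1$;
\item $\sup\{|\Cor_n(v,g)|:\|v\|_{C^1}\le1,\ \|g\|_\infty\le1\}\ge e^{-C\sqrt n}$ for all large $n$.
\end{enumerate}
Moreover, for $\f$ in a residual subset of $\cn$, item 2 holds and $\psi\mapsto\rho_\psi\in L^1$ is not H\"older continuous at $\f$.
\end{maintheorem}

Item 2 settles in the negative, for generic maps, the integrability question that arises in \cite{Gu}. Item 3 shows that the rate in \cite{Go}, where $g$ is only assumed bounded, is sharp. The situation changes when $g$ is H\"older.

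\begin{maintheorem}\label{t.C}
Given $0<\nu<1$ there are $C,\gamma>0$ and $\tau<1$ such that, for all $\f,\psi\in\cn$, all $v,g\in C^\nu(M)$ and all $n\ge0$,
$$
|\Cor_n(v,g)|\le C\tau^n\|v\|_{C^\nu}\|g\|_{C^\nu},\qquad
\Big|\int g\,d\mu_\f-\int g\,d\mu_\psi\Big|\le C\|g\|_{C^\nu}\|\f-\psi\|_{C^0}^\gamma .
$$
\end{maintheorem}

\begin{maintheorem}\label{t.D}
Suppose that $b(\theta)=\sin2\pi\theta$ and $d\ge140$, or that $b$ is real analytic and $d$ is large enough. Then, for every $g\in C^2(M)$, the function $\f\mapsto\int g\,d\mu_\f$ is of class $C^1$ on $\cn$. Its derivative in the direction $X\in C^3(M,\RR^2)$ is
\begin{equation}\label{e.response}
\sum_{j=0}^\infty\int D(g\circ\f^j)(\f(z))\,X(z)\,d\mu_\f(z),
\end{equation}
and the $j$-th term is bounded by $C\tau^j\|g\|_{C^2}\|X\|_{C^2}$, with $\tau<1$.
\end{maintheorem}

We do not know whether Theorem~\ref{t.D} holds for the sine when $16\le d<140$. Nor do we treat the smaller degrees studied in \cite{BST}.

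The main tool is a spectral gap for the transfer operator on a space of distributions. The space and the integration by parts in Lemma~\ref{l.phase} are modelled on Baladi--Tsujii \cite{BT}. The idea of gaining contraction by counting tangencies is due to Tsujii \cite{T1,T2}; see also \cite{AGT,Z,CL}. The transfer operators in those works come from local diffeomorphisms. What lets us handle folds is Lemma~\ref{l.fold}, which is related to the classical embeddings between Besov spaces and functions of bounded $2$-variation \cite{BP}.

\section{Admissible curves}\label{s.curves}

From now on $C$ and $c$ are positive constants that may change from line to line. Except in Section~\ref{s.periodic}, and unless otherwise indicated, they do not depend on $\f\in\cn$. We shall shrink $\cn$ finitely many times. The following known facts are used for one map at a time, with no claim of uniformity.

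\begin{Theorem}\label{t.known}
Let $\f\in\cn$ and $\Lambda=\bigcap_{n\ge0}\f^n(M)$.
\begin{enumerate}
\item {\rm\cite{V,A1,AV,Go}} There is a unique absolutely continuous invariant probability $\mu_\f$. It is mixing, both its Lyapunov exponents are positive, and its basin has full Lebesgue measure.
\item {\rm\cite[Theorem C]{AV}} Every non-empty open set has an iterate containing $\Lambda$.
\item {\rm\cite{ALP}} On some disc $\Delta$ the map $\f$ induces an expanding Markov map with full branches, bounded distortion and integrable return time.
\end{enumerate}
\end{Theorem}

Each level set of the first coordinate of $\f$ consists of $d$ almost vertical graphs over $I$, along which the second coordinate is strictly concave. So every point has at most $2d$ pre-images. Looking along these graphs one also sees that $W=S^1\times[-\e_0,\sqrt{a_0}+\e_0]$ satisfies $W\subset\f(W)$, for some $\e_0>0$ independent of $\al$. Thus $W\subset\Lambda$.

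The invariant density of the induced map is bounded away from zero, and so the same is true of $\rho_\f$ on $\Delta$. If $\f^n(\Delta)\supset\Lambda\supset E$, then $\mu_\f(E)\ge\mu_\f(\Delta\cap\f^{-n}E)$ and $m(E)\le\sup|\det D\f^n|\;m(\Delta\cap\f^{-n}E)$. Therefore
\begin{equation}\label{e.lower}
\rho_\f\ge c_\f>0\quad\text{almost everywhere on }\Lambda\supset W .
\end{equation}
Almost every orbit enters $W$, and so mixing gives
\begin{equation}\label{e.weak}
\f^n_*(u\,m)\to\Big(\int u\,dm\Big)\mu_\f\quad\text{weakly, for every }u\in L^1(M).
\end{equation}

We need two estimates on derivatives. Write covectors as $\xi=(\xi_1,\xi_2)$, with $\xi_1$ dual to $\theta$. If $|\xi_1|\ge|\xi_2|$, then $\xi'=D\f^*\xi$ satisfies $|\xi_1'|\ge15|\xi_1|$ and $|\xi_2'|\le5|\xi_1|$. Hence, for all $n\ge1$,
\begin{equation}\label{e.cone}
|\xi_1|\ge|\xi_2|,\ \ \xi'=(D\f^n)^*\xi\quad\Longrightarrow\quad
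|\xi_1'|\ge3|\xi_2'|,\ \ |\xi'|\ge10^n|\xi| .
\end{equation}
Next, let $-\beta$ be the negative fixed point of $q$. Then $\beta^2=\beta+a_0$, $a_0<\beta<2$ and $I\subset(-\beta,\beta)$. In the metric $|dx|/\sqrt{\beta^2-x^2}$ the derivative of $q$ has norm $2|x|/\sqrt{\beta-a_0+x^2}<2$. So, for small $\al$, there are $\lambda\in(1,2)$ and $C_1\ge1$ with
\begin{equation}\label{e.lambda}
|\partial_x\f_\al^n|\le C_1\lambda^n\quad\text{for all }n\ge1 .
\end{equation}

Put $\Delta_1=4\|b'\|_\infty/(d-4)$ and $\Delta_2=4\|b''\|_\infty/(d^2-4)$, and define
$$
\kappa=\max_{\theta\in S^1,\,y\in\RR}\ \sum_{\pm}\#\big\{\theta'\in S^1: d\theta'=\theta,\ |b'(\theta')\mp y|\le\Delta_1\big\}.
$$

\begin{Lemma}\label{l.kappa}
At every point of $S^1$, either $|b'|>\Delta_1$ or $|b''|>\Delta_2$. Moreover, $\kappa<d$. Under the hypotheses of Theorem~\ref{t.D} we have $4\kappa\le d$.
\end{Lemma}

\begin{proof}
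For a Morse function the first claim is clear when $d$ is large. Let $d\to\infty$ along a sequence for which the maximizing values of $y$ converge to some $y_0$. Since the pre-images $\theta'$ become equidistributed, the upper limit of $\kappa/d$ is at most the sum of the lengths of $\{b'=y_0\}$ and $\{b'=-y_0\}$. This sum vanishes if $y_0=0$ or $b$ is analytic. Otherwise it is less than $1$, because the two sets are disjoint and avoid a neighbourhood of the critical points of $b$.

For the sine, the first claim holds because $|\cos|>1/3$ or $|\sin|>1/63$ at every point. To estimate $\kappa$ we count values of $\cos2\pi\theta'$ in two windows with centres $\pm y$, $y\ge0$, and radius $4/(d-4)\le1/3$. If $y>1/3$ the windows are disjoint. Some $\theta'$ has $|\cos2\pi\theta'|>0.98$ and another has $|\cos2\pi\theta'|<0.2$, and they cannot both be counted. If $y\le1/3$, each window corresponds to two arcs of length at most $\arcsin(2/3)/2\pi<1/8$, so the count is at most $4(d/8+1)<d$. Finally, any window corresponds to at most two arcs, of total length at most $\pi^{-1}\arccos(1-8/(d-4))$. Thus
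$$
\frac\kappa d\le\frac2\pi\arccos\Big(1-\frac8{d-4}\Big)+\frac4d .
$$
The right side decreases with $d$ and is less than $0.249$ for $d=140$.
\end{proof}

Consider the cone of covectors $\cone=\{\eta:|\eta_1|\le2|\eta_2|\}$.

\begin{Lemma}\label{l.count}
There is $C_2$ such that, for all $n\ge1$, $y\in M$ and $\xi\ne0$, at most $C_2\kappa^n$ regular points $z$ of $\f_\al^n$ satisfy $\f_\al^n(z)=y$ and $D\f_\al^n(z)^*\xi\in\cone$.
\end{Lemma}

\begin{proof}
For such a point there is $|\sigma_0|\le2$ such that $\xi$ annihilates $D\f_\al^n(z)(1,\sigma_0)$. Write $z_j=(\theta_j,x_j)=\f_\al^j(z)$, and let $\sigma_j$ be the slope of $D\f_\al^j(z)(1,\sigma_0)$. Then $\sigma_n$ is determined by $\xi$, and
$$
d\sigma_{j+1}=\al b'(\theta_j)-2x_j\sigma_j .
$$
As $\max_I|2x|<4$, there is $j_0=j_0(\al)$ such that $|\sigma_j|\le\al\Delta_1/4$ for $j\ge j_0$. Consequently,
$$
|b'(\theta_j)-d\sigma_{j+1}/\al|\le\Delta_1\quad\text{for } j_0\le j<n .
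$$
Suppose $z_{j+1},\dots,z_n$ and $\theta_j$ are given. They determine $\sigma_{j+1}$, and leave at most two possibilities for $(x_j,\sigma_j)$, which are opposite to each other. If $j>j_0$, these two possibilities together allow at most $\kappa$ choices of $(x_j,\theta_{j-1})$. For the other values of $j$ there are at most $2d$ choices. The lemma follows by backward induction.
\end{proof}

The next estimate is a version of one in \cite[Section 2.1]{V}. We include the proof to cover maps that are not skew-products.

\begin{Lemma}\label{l.flat}
For all $j\ge0$ and $\e>0$ we have $m\{|\det D\f|\circ\f^j<\e\}\le C\sqrt\e$. Consequently, $\mu_\f\{|\det D\f|<\e\}\le C\sqrt\e$.
\end{Lemma}

\begin{proof}
Call a curve {\em admissible\/} if it is locally a graph $x=Y(\theta)$ with $|Y'|\le\al\Delta_1/4$ and $|Y''|\le\al\Delta_2/4$. The map $\f_\al$ replaces $Y'$ and $Y''$ by
$$
(\al b'-2YY')/d\quad\text{and}\quad(\al b''-2Y'^2-2YY'')/d^2 .
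$$
For small $\al$ we have $|2YY'|\le\al\Delta_1$ and $|2Y'^2+2YY''|\le\al\Delta_2$, with a uniform margin. So admissibility is strictly preserved by $\f_\al$, and hence preserved by all $\f\in\cn$.

Consider $Z(\theta)=\det D\f(\f(\theta,Y(\theta)))$. For $\f=\f_\al$ this is $-2d(a_0+\al b-Y^2)$. By Lemma~\ref{l.kappa} the circle is covered by finitely many arcs, independent of $Y$, on each of which either $|Z'|\ge c$ throughout or $|Z''|\ge c$ throughout. This persists for $\f\in\cn$. It follows that $\{|Z|<\e\}$ has length at most $C\sqrt\e$ in any interval of length one.

For $j\ge1$, divide a horizontal circle into $d^{j-1}$ arcs that $\f^{j-1}$ maps onto admissible graphs over intervals of length one. Along admissible curves the first coordinate is uniformly expanded, with uniformly Lipschitz derivative. So the distortion on each arc is bounded, and Fubini's theorem gives the first claim. The case $j=0$ is obvious. The second claim follows from (\ref{e.weak}).
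\end{proof}

\section{Transfer operators}\label{s.transfer}

We view $M$ inside the torus $\TT=S^1\times(\RR/4\ZZ)$. Fix a smooth function $0\le\chi\le1$, supported in the interior of $M$ and equal to $1$ near $\f(M)$ for all $\f\in\cn$. Define
$$
\cl u=\cl_\f u=\f_*(\chi u),\qquad \ell(u)=\langle u,\chi\rangle .
$$
Then $\cl^nu=\f^n_*(\chi u)$ and $\ell(\cl u)=\ell(u)$.

Let $1=\sum_{l\ge0}p_l(\xi)$ be a standard smooth radial dyadic partition of unity, with $p_0$ supported in $|\xi|\le2$ and $p_l$ in $2^{l-1}\le|\xi|\le2^{l+1}$. Let $0\le\omega\le1$ be even, homogeneous of degree zero, smooth away from the origin, supported in $\cone$, and equal to $1$ where $|\xi_1|\le|\xi_2|$. We use the Fourier multipliers
$$
P_l=p_l(D),\qquad Q_l=(\omega p_l)(D)\ \ (l\ge1),\qquad Q_0=P_0,\qquad R_l=P_l-Q_l .
$$
They are uniformly bounded on $L^1$, $L^2$ and $L^\infty$. If $G$ has spectrum in $|\xi|\le2^{k+1}$, then Bernstein's inequalities give $\|G\|_\infty\le C2^k\|G\|_2\le C4^k\|G\|_1$ and $\|\nabla G\|_r\le C2^k\|G\|_r$.

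Let $\cb=\cb^{s,p}$ be the Banach space of distributions on $\TT$ for which
$$
\|u\|=\|u\|_{s,p}=\sum_{l\ge0}\big(2^{-sl}\|Q_lu\|_2+2^{pl}\|R_lu\|_1\big)<\infty .
$$
We always suppose that
\begin{equation}\label{e.sp}
\tfrac12<s<\tfrac34\ \text{ and }\ p=\tfrac54,\qquad\text{or}\qquad
\tfrac32<s<\tfrac74\ \text{ and }\ p=\tfrac14 .
\end{equation}
In particular, $s+p<2$. Trigonometric polynomials are dense in $\cb$, and
\begin{equation}\label{e.pair}
|\langle u,g\rangle|\le C\|u\|\,\|g\|_{C^2}.
\end{equation}
A {\em $Q_l$-block\/} is a function $v$ whose spectrum lies in the support of the symbol of $Q_l$. For such a function we put $\|v\|_*=2^{-sl}\|v\|_2$. We define {\em $R_l$-blocks\/} in the same way, with $\|v\|_*=2^{pl}\|v\|_1$.

\begin{Lemma}\label{l.phase}
Let $F:M\to\TT$ be $C^3$ and let $h$ be a $C^2$ function supported in $\supp\chi$. Let $G$ and $v$ have spectra in symmetric sets $E\subset\{|\xi|\le2^{k+1}\}$ and $E'\subset\{|\eta|\le2^{l+1}\}$, respectively. Put $N=2^{\max(k,l)}$, and suppose that
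$$
|DF(z)^*\xi-\eta|\ge cN\quad\text{for } z\in\supp h,\ \xi\in E,\ \eta\in E' .
$$
Then
$$
\Big|\int h\,v\cdot G\circ F\,dm\Big|\le CN^{-2}\|h\|_{C^2}\|v\|_1\|G\|_\infty ,
$$
where $C$ depends only on $c$ and on a bound for $\|F\|_{C^3}$.
\end{Lemma}

\begin{proof}
By a partition of unity we may suppose that $h$ has small support, and lift everything to $\RR^2$. Mollifying indicator functions, choose symbols $a$ and $a'$ equal to $1$ on $E$ and $E'$, with derivatives of order $j$ bounded by $C_j2^{-kj}$ and $C_j2^{-lj}$, and on whose supports the hypothesis holds with $c/2$. The integral equals $\iint K(y,z')G(y)v(z')\,dy\,dz'$, where
$$
K(y,z')=(2\pi)^{-4}\iiint e^{i\xi\cdot(y-F(z))+i\eta\cdot(z-z')}a(\xi)a'(\eta)h(z)\,dz\,d\xi\,d\eta .
$$
Integrate by parts twice in $z$, using the vector field $(\eta-DF^*\xi)/|\eta-DF^*\xi|^2$. This replaces $h$ by an amplitude whose derivatives of order $j$ in $(\xi,\eta)$ are bounded by $C_jN^{-2-j}\|h\|_{C^2}$. Integration by parts in $\xi$ and $\eta$ then gives
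$$
|K(y,z')|\le\frac{C\|h\|_{C^2}}{N^2}\int_{\supp h}\frac{4^k}{(1+2^k|y-F(z)|)^3}\,\frac{4^l}{(1+2^l|z-z'|)^3}\,dz .
$$
It remains to integrate in $y$, and then against $|v(z')|$.
\end{proof}

No invertibility of $F$ was needed above. The next lemma deals with the frequencies that are created at the critical set.

\begin{Lemma}\label{l.fold}
Let $F=\f^n$, let $h$ be supported in $\supp\chi$ with $\|h\|_{C^1}\le1$, and let $G$ have spectrum in $|\xi|\le2^{k+1}$. Then $H=h\cdot G\circ F$ satisfies
$$
\|H\|_2\le C2^{k/2}\|G\|_2\quad\text{and}\quad
\Big|\int vH\,dm\Big|\le C2^{(k-l)/2}\|v\|_2\|G\|_2
$$
for every $Q_l$-block $v$. The constant $C$ depends on $n$.
\end{Lemma}

\begin{proof}
We may take $G$ and $h$ real, with $\|G\|_2=1$. Write $F=(F_1,F_2)$. The function $S(\theta)=\sup_x|G(\theta,x)|^2$ has integral at most $C\int(G^2+|G\,\partial_xG|)\,dm\le C2^k$. Since $\theta\mapsto F_1(\theta,x)$ is an expanding covering of degree $d^n$, we get
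\begin{equation}\label{e.trace}
\int_M|G\circ F|^2\,dm\le\int_MS\circ F_1\,dm\le C2^k .
\end{equation}
This proves the first inequality, and the second one for $l=0$.

Let $V=\partial_x+w\,\partial_\theta$, where $w=-\partial_xF_1/\partial_\theta F_1$ on $\supp\chi$. By (\ref{e.cone}) we have $|w|\le1/3$, and we extend $w$ to $\TT$ keeping this bound and a bound on its $C^2$ norm. On $\supp\chi$ we have $DF\,V=(0,\det DF/\partial_\theta F_1)$. Therefore
$$
\int\big|V(H|H|)\big|\,dm\le C\int_M|G\circ F|^2\,dm+C\int_M|G\,\partial_xG|\circ F\;|\det DF|\,dm\le C2^k ,
$$
by (\ref{e.trace}) and because $F$ is at most $(2d)^n$-to-one. Let $\Phi_t$ be the flow of $V$. Real numbers satisfy $|y-y'|^2\le2\big|y|y|-y'|y'|\big|$, and so
$$
\|H\circ\Phi_t-H\|_2^2\le Ct2^k\quad\text{for }0\le t\le1 .
$$
Take $t=2^{-l}$ and $\bar H=t^{-1}\int_0^tH\circ\Phi_r\,dr$. As $V\bar H=(H\circ\Phi_t-H)/t$, we find
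\begin{equation}\label{e.split}
\|H-\bar H\|_2+2^{-l}\big(\|V\bar H\|_2+\|\bar H\|_2\big)\le C2^{(k-l)/2}.
\end{equation}
Let $\tilde Q$ be a multiplier like $Q_l$, whose symbol equals $1$ on the support of the symbol of $Q_l$ and is supported in $\{|\eta_1|\le\frac52|\eta_2|,\ |\eta|\ge2^{l-2}\}$. Then $\|w\,\partial_\theta\tilde Q\bar H\|_2\le\frac56\|\partial_x\tilde Q\bar H\|_2$. By Friedrichs' lemma the commutator $[V,\tilde Q]$ is bounded on $L^2$, uniformly in $l$. Hence
$$
2^l\|\tilde Q\bar H\|_2\le C\|\partial_x\tilde Q\bar H\|_2\le C\|V\tilde Q\bar H\|_2\le C\big(\|V\bar H\|_2+\|\bar H\|_2\big).
$$
With (\ref{e.split}) this gives $\|\tilde QH\|_2\le C2^{(k-l)/2}$. Since $\tilde Qv=v$, the proof is complete.
\end{proof}

Fix $n\ge1$, and let $F=\f^n$ and $\ct u=F_*(\chi hu)$, where $\|h\|_{C^2}\le1$. Put $N=2^{\max(k,l)}$. By duality and Bernstein's inequalities, the two lemmas give the following estimates. The constant $C$ depends on $n$, and $C_0$ does not. If $v$ is an $R_l$-block, then
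\begin{align}
\|Q_k\ct v\|_2&\le C\min(2^k,2^{l+k/2})\|v\|_1,\label{e.QR}\\
\|R_k\ct v\|_1&\le\begin{cases}C_0\|v\|_1&\text{for all }k,\\ CN^{-2}\|v\|_1&\text{if }2^k\ge8\cdot10^{-n}2^l.\end{cases}\label{e.RR}
\end{align}
If $v$ is a $Q_l$-block, then
\begin{align}
\|R_k\ct v\|_1&\le CN^{-2}\|v\|_2,\label{e.RQ}\\
\|Q_k\ct v\|_2&\le C2^{(k-l)/2}\|v\|_2.\label{e.QQ}
\end{align}
In (\ref{e.RR}) and (\ref{e.RQ}) the hypothesis of Lemma~\ref{l.phase} follows from (\ref{e.cone}). Finally, let $v$ be a $Q_l$-block with $l\ge1$, and let $k\le l+t_1$ for some fixed $t_1$. Then
\begin{equation}\label{e.low}
|\partial_xF|\le2^{l-k-5}\text{ on }\supp(\chi h)\quad\Longrightarrow\quad\|Q_k\ct v\|_2\le C2^k4^{-l}\|v\|_2 ,
\end{equation}
where $C$ depends also on $t_1$. Indeed, for the frequencies involved, the second component of $\eta$ has size at least $2^{l-3}$, and that of $DF^*\xi$ at most $2^{l-4}$.

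\begin{Proposition}\label{p.bounded}
For each $n\ge1$ we have $\|\f^n_*(\chi hu)\|\le C\|h\|_{C^2}\|u\|$. Moreover, for each $u\in\cb$ the map $\f\mapsto\cl_\f^nu\in\cb$ is continuous.
\end{Proposition}

\begin{proof}
We sum the preceding estimates over $k$, with the weights in the norm. Below, $o(1)$ is a quantity that tends to zero as $l\to\infty$, uniformly in $\f$ and $v$.

For an $R_l$-block, (\ref{e.QR}) contributes at most $C2^l\|v\|_1$ in the first case of (\ref{e.sp}), and $C\|v\|_1$ in the second. Both are $o(1)\|v\|_*$. Together with (\ref{e.RR}) this gives
\begin{equation}\label{e.Rblock}
\|\ct v\|\le\big(C_0'10^{-np}+o(1)\big)\|v\|_*,
\end{equation}
with $C_0'$ independent of $n$.

For a $Q_l$-block, (\ref{e.RQ}) contributes $C2^{(p+s-2)l}\|v\|_*=o(1)\|v\|_*$. Take $t_0\ge0$ with $2^{t_0-5}\ge\sup|\partial_xF|$. By (\ref{e.low}), the terms $Q_k$ with $k\le l-t_0$ contribute $C(2^{-l}+2^{(s-2)l})\|v\|_*=o(1)\|v\|_*$. By (\ref{e.QQ}), the term with $k=l+t$ contributes at most $C2^{-(s-1/2)t}\|v\|_*$, and this is summable over $t>-t_0$.

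Thus $\|\ct v\|\le C\|v\|_*$ for every block. Writing $u=\sum_l(Q_lu+R_lu)$ we get the first claim. If $u$ is a trigonometric polynomial, the series defining $\|\cl^n_\f u\|$ converges uniformly in $\f$, and each Fourier coefficient of $\cl_\f^nu$ is continuous in $\f$. The second claim follows by density.
\end{proof}

When $k-l$ is bounded, transversality improves the constant in (\ref{e.QQ}).

\begin{Lemma}\label{l.trans}
There is $C_3$ with the following property. Given $n\ge1$ and $t\in\ZZ$, for all $\f$ in some neighbourhood of $\f_\al$ and all $Q_l$-blocks $v$,
$$
\|Q_{l+t}\cl^nv\|_2\le\big(C_3(\kappa/d)^{n/2}2^{t/2}+o(1)\big)\|v\|_2\quad\text{as }l\to\infty .
$$
\end{Lemma}

\begin{proof}
Write $k=l+t$, $F=\f^n$ and $F_0=\f_\al^n$, and suppose $\|v\|_2=1$. The implied constants below may depend on $n$ and $t$.

\paragraph{Step 1.} {\em Removing the critical set.}
Choose a smooth function $0\le\chi_t\le1$, equal to $1$ where $|\partial_xF_0|\ge2^{-t-6}$ and supported where $|\partial_xF_0|\ge2^{-t-7}$. For $\f$ close to $\f_\al$, (\ref{e.low}) shows that the weight $\chi(1-\chi_t)$ contributes $O(2^{-l})$. So it is enough to estimate $Q_ku$, where $u=F_*(\chi\chi_tv)$. On the compact set $K=\supp(\chi\chi_t)$ we have $|\det DF|\ge d^n2^{-t-8}$. In particular, $\|u\|_2=O(1)$.

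\paragraph{Step 2.} {\em Separating the branches.}
Given $y\in\TT$, let $z_1,\dots,z_r$ be its pre-images under $F_0$ in $K$. By Lemma~\ref{l.count}, each $\xi\ne0$ lies in at most $C_2\kappa^n$ of the closed cones $(DF_0(z_j)^*)^{-1}\cone$. By compactness the same holds for some slightly wider closed cones $\Sigma_j$. Choose disjoint open discs $U_j\ni z_j$, and then a closed disc $B$ around $y$, so small that the following hold for $F=F_0$ and some $c>0$:
\begin{itemize}
\item $F$ is an embedding on the closure of each $U_j$;
\item $\operatorname{dist}(DF(z)^*\xi,\cone)\ge c|\xi|$ for $z\in U_j$ and $\xi\notin\Sigma_j$;
\item $K\cap F^{-1}(B)\subset\bigcup_jU_j$.
\end{itemize}
Cover $\TT$ by the interiors of finitely many such discs $B$. The three properties persist, with a smaller $c$, for $\f$ close to $\f_\al$. Take smooth real functions $\psi_B$ supported in $B$, with $\sum_B\psi_B^2=1$. Then
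$$
\psi_Bu=\sum_ju_{B,j},\qquad u_{B,j}=F_*(h_{B,j}v),\qquad h_{B,j}=\mathbf 1_{U_j}\,\chi\chi_t\,\psi_B\circ F .
$$
The weights $h_{B,j}$ are $C^2$, with uniformly bounded norms. Changing variables,
\begin{equation}\label{e.diag}
\sum_{B,j}\|u_{B,j}\|_2^2=\int\frac{(\chi\chi_t)^2|v|^2}{|\det DF|}\,dm\le2^{t+8}d^{-n}.
\end{equation}

\paragraph{Step 3.} {\em Orthogonality.}
By Lemma~\ref{l.phase}, the part of $Q_ku_{B,j}$ with frequencies outside $\Sigma_j$ has $L^2$-norm $O(2^{-l})$. So Plancherel's theorem and the Cauchy--Schwarz inequality give
$$
\|Q_k(\psi_Bu)\|_2\le\Big(C_2\kappa^n\sum_j\|u_{B,j}\|_2^2\Big)^{1/2}+O(2^{-l}).
$$
We have $\|Q_ku\|_2^2=\sum_B\|\psi_BQ_ku\|_2^2$, and $[\psi_B,Q_k]$ has norm $O(2^{-k})$ on $L^2$. The lemma now follows from (\ref{e.diag}), with $C_3=16\sqrt{C_2}$.
\end{proof}

\begin{Proposition}\label{p.contract}
Suppose $\kappa\lambda^{2s-1}<d$. Then there are $n$ and $L$ such that, after shrinking $\cn$, the finite rank operator $P=\sum_{l\le L}P_l$ satisfies $\|\cl_\f^n(1-P)\|\le1/2$ for all $\f\in\cn$.
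\end{Proposition}

\begin{proof}
It suffices to show that $\|\cl^nv\|\le\frac12\|v\|_*$ for all blocks with $l>L$. For $R_l$-blocks this follows from (\ref{e.Rblock}), if $n$ and then $L$ are large.

For $Q_l$-blocks we return to the proof of Proposition~\ref{p.bounded}. By (\ref{e.lambda}), for $\f$ close to $\f_\al$ we may take $2^{t_0}\le2^7C_1\lambda^n$. Use Lemma~\ref{l.trans} for $-t_0<t\le t_1$, and (\ref{e.QQ}) for $t>t_1$. This gives
$$
\|\cl^nv\|\le\Big(C_4\big(\kappa\lambda^{2s-1}/d\big)^{n/2}+C(n)\,2^{-(s-1/2)t_1}+o(1)\Big)\|v\|_*,
$$
where $C_4$ depends on neither $n$ nor $t_1$, and $C(n)$ does not depend on $t_1$. We choose $n$, then $t_1$, then $\cn$, and finally $L$.
\end{proof}

\section{Exponential mixing}\label{s.mixing}

\begin{Proposition}\label{p.gap}
Suppose $\kappa\lambda^{2s-1}<d$. After shrinking $\cn$, there are $C>0$ and $\tau<1$ such that $\|\mu_\f\|\le C$ and
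$$
\|\cl_\f^ju-\ell(u)\mu_\f\|\le C\tau^j\|u\|\quad\text{for all }\f\in\cn,\ u\in\cb,\ j\ge0 .
$$
\end{Proposition}

\begin{proof}
Let $n$ and $P$ be as in Proposition~\ref{p.contract}. Write $A_\f=\cl_\f^n$, $A=A_{\f_\al}$ and $\mu=\mu_{\f_\al}$. The essential spectral radius of $A$ is at most $1/2$. So the spectral subspace $E$ associated to $\{|z|\ge1\}$ has finite dimension, and the iterates of $A$ decay exponentially on the complementary subspace. We have $E\ne0$ because $A$ preserves $\ell$.

By density, each element of $E$ is the spectral projection of a trigonometric polynomial. Then (\ref{e.weak}) shows that its iterates converge, as distributions and hence in $E$, to a multiple of $\mu$. All eigenvalues on $E$ have modulus at least $1$, so this forces $A|E$ to be the identity and $E$ to be spanned by $\mu$. Hence $\|A^ju-\ell(u)\mu\|\le C\tau_0^j\|u\|$ for some $\tau_0\in(1/2,1)$.

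We pass to nearby maps by an elementary form of the argument in \cite{KL}. With $S=A_\f(1-P)$ we have
$$
A_\f^j=S^j+\sum_{i=0}^{j-1}A_\f^{j-i}PS^i .
$$
Since $P$ has finite rank, Proposition~\ref{p.bounded} implies that $A_\f^rP\to A^rP$ in norm as $\f\to\f_\al$, for every $r$. So, if $\|u\|\le1$, then $A_\f^ju=a\mu+e$, where $a$ is a scalar and $\|e\|\le Cj\tau_0^j+\e_j(\f)$, with $\e_j(\f)\to0$ as $\f\to\f_\al$. If $\ell(u)=0$, then $|a|=|\ell(e)|\le C\|e\|$. Choosing $j$ and then $\cn$, we get $\|A_\f^ju\|\le1/2$ in this case.

Thus $\cl_\f^j$ decays exponentially on $\ker\ell$, uniformly in $\f$. In particular, $\cl^j_\f1/\ell(1)$ converges in $\cb$ to a limit of uniformly bounded norm. By (\ref{e.weak}) this limit is $\mu_\f$.
\end{proof}

As $\kappa<d$, the proposition applies for some $s>1/2$ close to $1/2$. From now on $\cb$ and $\|\cdot\|$ refer to such an $s$ and to $p=5/4$.

\begin{proof}[Proof of Theorem~\ref{t.C}]
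The measures involved are supported in $\supp\chi$, so we may regard observables as functions on $\TT$. Suppose first that $v$ and $g$ are $C^2$. Applying Proposition~\ref{p.gap} to $u=\f_*(\chi v\mu_\f)$, and using Proposition~\ref{p.bounded} and (\ref{e.pair}), we get $|\Cor_n(v,g)|\le C\tau^n\|v\|_{C^2}\|g\|_{C^2}$.

Now let $\delta=\|\f-\psi\|_{C^0}$. Then $|g\circ\f^j-g\circ\psi^j|\le C^j\delta\|g\|_{C^1}$ for $j\ge1$. Applying Proposition~\ref{p.gap} to $u=1$ for both maps, we bound the difference of the averages of $g$ by $(C\tau^j+C^j\delta)\|g\|_{C^2}$. Taking $j$ to be a small multiple of $\log(1/\delta)$, we find $\gamma>0$ with
\begin{equation}\label{e.holder}
\Big|\int g\,d\mu_\f-\int g\,d\mu_\psi\Big|\le C\delta^\gamma\|g\|_{C^2}.
\end{equation}
Mollifying a $C^\nu$ function at scale $r$ changes it by $O(r^\nu)$ and gives a function with $C^2$ norm $O(r^{-2})$. Taking $r$ to be a small power of $\tau^n$ or of $\delta$, we obtain both statements.
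\end{proof}

\section{Linear response}\label{s.response}

\begin{proof}[Proof of Theorem~\ref{t.D}]
We have $\kappa\lambda^2<4\kappa\le d$. So, taking $s$ close enough to $1/2$, Proposition~\ref{p.gap} holds in $\cb^{s+1,1/4}$ as well as in $\cb^{s,5/4}$. By Bernstein's inequality, partial derivatives are bounded operators from $\cb^{s,5/4}$ to $\cb^{s+1,1/4}$.

Let $\f$ and $\psi=\f+X$ belong to $\cn$, and put $\f_t=\f+tX$. Testing against smooth functions we see that
$$
u:=\cl_\psi\mu_\f-\mu_\f=-\int_0^1\operatorname{div}\big((\f_t)_*(\chi X\mu_\f)\big)\,dt ,
$$
where the push-forward acts on each component. Proposition~\ref{p.bounded} gives $\|u\|_{s+1,1/4}\le C\|X\|_{C^2}$. Moreover, $\ell(u)=0$ and $\mu_\psi-\mu_\f=\sum_{j\ge0}\cl_\psi^ju$. Therefore
$$
\int g\,d\mu_\psi-\int g\,d\mu_\f=\sum_{j=0}^\infty\int\big(g\circ\psi^j\circ\psi-g\circ\psi^j\circ\f\big)\,d\mu_\f ,
$$
and the $j$-th term is bounded by $C\tau^j\|g\|_{C^2}\|X\|_{C^2}$. For fixed $j$, this term differs from the $j$-th term of (\ref{e.response}) by $O(\|X\|_{C^1}^2)$. Replacing $X$ by $tX$ and letting $t\to0$, we see that the terms of (\ref{e.response}) obey the same bound. Differentiability and the formula follow by dominated convergence.

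Finally, $\mu_\f$ is weakly continuous in $\f$, and the unit ball of $C^3$ is relatively compact in $C^0$. So each term of (\ref{e.response}) depends continuously on $\f$ as a functional on $C^3$. The series converges uniformly, and hence the derivative is continuous.
\end{proof}

\section{Statistical stability}\label{s.stability}

In view of (\ref{e.holder}), Theorem~\ref{t.A} reduces to a uniform estimate for the high frequencies of $\rho_\f$. We obtain it by discarding the orbits that contract too much.

The Lyapunov exponents of $\f_\al$ are $\log d$ and a positive number. So we may fix $d'>d$ such that the function
$$
\zeta=\zeta_\f=\log\big(d'/|\det D\f|\big)
$$
has negative integral with respect to $\mu_\f$ when $\f=\f_\al$. It is uniformly bounded from below, and by Lemma~\ref{l.flat} it has a uniform exponential tail. So (\ref{e.holder}) implies that $\int\zeta\,d\mu_\f\le-c$ for all $\f\in\cn$, once $\cn$ is small. It follows that there are $t\in(0,1/4)$ and $c_0>0$ with
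\begin{equation}\label{e.moment}
\int e^{t\zeta}\,d\mu_\f\le1-2c_0\quad\text{and}\quad\int e^{t\zeta}\circ\f^i\,dm\le C\quad\text{for all }i\ge0 .
\end{equation}
Since $\|D\f_\al^j\|\le Cd^j$, we may also suppose that $\|D\f^j\|\le Cd'^j$ on $\cn$. Writing $S_j\zeta=\sum_{i<j}\zeta\circ\f^i$, we get
\begin{equation}\label{e.inverse}
\|(D\f^j)^{-1}\|=\|D\f^j\|/|\det D\f^j|\le C\exp S_j\zeta .
\end{equation}
Let $m_\chi=\chi m$. The next lemma is a form of Viana's large deviation estimate \cite{V}. The division of time into about $\sqrt n$ progressions is also taken from his work.

\begin{Lemma}\label{l.large}
For all $i\ge0$ and $n\ge1$ we have $m_\chi\{S_n\zeta\circ\f^i\ge0\}\le Ce^{-c\sqrt n}$.
\end{Lemma}

\begin{proof}
We may suppose that $n$ is large. Put $K=\sqrt n$. Compose $\zeta$ with a smooth truncation to obtain $\tilde\zeta\le\zeta$, equal to $\zeta$ on $\{\zeta\le K\}$ and constant on $\{\zeta\ge K+1\}$. By Lemma~\ref{l.flat}, we have $S_n\zeta\circ\f^i=S_n\tilde\zeta\circ\f^i$ outside a set of measure $Cne^{-K/2}$.

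The function $h=e^{t\tilde\zeta}$ has $C^2$ norm at most $e^{CK}$. So there is $H=e^{C'K}$ such that $\|\cl(hu)\|\le H\|u\|$ and $|\ell(hu)|\le H\|u\|$ for all $u\in\cb$. Given $r\ge0$ and $L\ge1$, define positive measures
$$
u_0=\cl^r1,\qquad u_{j+1}=\cl^L(hu_j),
$$
and put $e_j=u_j-\ell(u_j)\mu_\f$. By Proposition~\ref{p.gap} we can choose $L\le CK$, independent of $r$, so that
$$
\|e_{j+1}\|\le H^{-3}\big(\ell(u_j)+\|e_j\|\big).
$$
By (\ref{e.moment}) we also have
$$
\ell(u_{j+1})=\ell(hu_j)\le(1-2c_0)\ell(u_j)+H\|e_j\| .
$$
Hence $a_j=\ell(u_j)+H^2\|e_j\|$ satisfies $a_{j+1}\le(1-c_0)a_j$. The second part of (\ref{e.moment}) gives $a_1\le C$. Thus, for all $r\ge0$ and $J\ge1$,
$$
\int\prod_{j<J}h\circ\f^{r+jL}\,dm_\chi=\ell(u_J)\le C(1-c_0)^J .
$$
Divide $\{i,\dots,i+n-1\}$ into $L$ arithmetic progressions of step $L$. H\"older's inequality yields
$$
\int\exp\Big(\frac tL\,S_n\tilde\zeta\circ\f^i\Big)\,dm_\chi\le C(1-c_0)^{n/L}\le Ce^{-c\sqrt n},
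$$
and Markov's inequality completes the proof.
\end{proof}

\begin{Corollary}\label{c.good}
Given $\e>0$ there are $C,c>0$ such that, outside a set of $m_\chi$-measure $Ce^{-c\sqrt n}$, we have $S_j\zeta\circ\f^i\le\e n$ for all $0\le i<i+j\le n$.
\end{Corollary}

\begin{proof}
Take $C_5>0$ with $\zeta\ge-C_5$, and put $r=[\e n/C_5]$. If $S_j\zeta\circ\f^i>\e n$, then $S_{j+r}\zeta\circ\f^i\ge0$. Apply Lemma~\ref{l.large} and sum over $i$ and $j$.
\end{proof}

\begin{Proposition}\label{p.regular}
For all $k\ge0$ and $\f\in\cn$ we have $\|P_k\rho_\f\|_1\le Ce^{-c\sqrt k}$.
\end{Proposition}

\begin{proof}
Fix a smooth function $\sigma:\RR\to[0,1]$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Define
$$
\Omega=\prod_{0\le i<i+j\le n}\sigma\big(S_j\zeta\circ\f^i-\e n\big).
$$
This function vanishes near the critical set of $\f^n$. So $u=\f^n_*(\Omega\chi)$ is a $C^1$ function, given by
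$$
u(y)=\sum_{\f^n(z)=y}\frac{\Omega(z)\chi(z)}{|\det D\f^n(z)|}.
$$
By Corollary~\ref{c.good}, $\|\cl^n1-u\|_1\le Ce^{-c\sqrt n}$.

For $z\in\supp\Omega$, regard $z_i=\f^i(z)$ locally as a function of $y$. Then (\ref{e.inverse}) gives $\|D_yz_i\|\le Ce^{\e n}$. Since $|D\zeta|\le Ce^\zeta$, we get $|D_y\zeta(z_i)|\le Ce^{2\e n}$ for $i<n$. So the $y$-derivatives of $\Omega(z)$, $\chi(z)$ and $\log|\det D\f^n(z)|$ are bounded by $Cn^3e^{2\e n}$. Changing variables back to $z$, we obtain $\|\nabla u\|_1\le Ce^{3\e n}$.

For $k\ge1$ we have $\|P_ku\|_1\le C2^{-k}\|\nabla u\|_1$. By (\ref{e.pair}), $\|P_kw\|_1\le C4^k\|w\|$ for $w\in\cb$. Hence Proposition~\ref{p.gap} gives
$$
\ell(1)\|P_k\rho_\f\|_1\le C4^k\tau^n+Ce^{-c\sqrt n}+C2^{-k}e^{3\e n}.
$$
Take $n=Ak$, where the integer $A$ satisfies $\tau^A\le1/8$, and fix $\e$ so that $e^{3\e A}\le\sqrt2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.A}]
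Let $\delta=\|\f-\psi\|_{C^0}$. By (\ref{e.holder}) and duality, $\|P_k(\rho_\f-\rho_\psi)\|_1\le C4^k\delta^\gamma$. We use this for $k\le K=\frac\gamma4\log_2(1/\delta)$, and Proposition~\ref{p.regular} for $k>K$. The result is
$$
\|\rho_\f-\rho_\psi\|_1\le C\delta^{\gamma/2}+C\sum_{k>K}e^{-c\sqrt k}\le C\exp\big(-c'\sqrt{\log(1/\delta)}\big).\qedhere
$$
\end{proof}

\section{Periodic critical points}\label{s.periodic}

In this section constants may depend on the map. The dense set in Theorem~\ref{t.B} is provided by the following closing lemma.

\begin{Proposition}\label{p.closing}
The $C^\infty$ maps that have a periodic critical point are dense in $\cn$.
\end{Proposition}

\begin{proof}
It is enough to approximate a $C^\infty$ map $\f\in\cn$. Its critical set $\cc$ is a smooth graph $x=Y(\theta)$, which is $C^1$ close to $\{x=0\}$.

The positive fixed point $x_*=\beta-1\in(0,\sqrt{a_0})$ of $q$ has $q'(x_*)<-1$. Let $U=S^1\times[x_*-\e_1,x_*+\e_1]$, with $\e_1$ small and independent of $\al$. Then $\f$ sends the two boundary circles of $U$ outside $U$, to opposite sides. Moreover, $\f:U\cap\f^{-1}(U)\to U$ is a uniformly expanding covering. Put $\Gamma=\bigcap_{j\ge0}\f^{-j}(U)$.

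\paragraph{Step 1.} {\em Some critical point lands in $\Gamma$.}
Let $m_\cc$ be the image of $m_\chi$ under $(\theta,x)\mapsto(\theta,Y(\theta))$. Lemma~\ref{l.phase}, applied to this map with $v=1$ and $E'=\{0\}$, gives $\|R_km_\cc\|_1\le C4^{-k}$. Also,
$$
\|Q_km_\cc\|_2^2\le\|Q_km_\cc\|_1\|Q_km_\cc\|_\infty\le C2^k .
$$
So $m_\cc\in\cb$, and $\cl^jm_\cc$ converges to a positive multiple of $\mu_\f$. By (\ref{e.lower}), both components of $M\setminus U$ have positive $\mu_\f$-measure. Hence some curve $\f^j(\cc)$ crosses $U$. Any arc that crosses $U$ has a subarc in $U$ whose image crosses $U$ again, and so it meets $\Gamma$.

We obtain $z_0\in\cc$ and $k\ge1$ with $y=\f^k(z_0)\in\Gamma$. Replacing $z_0$ by the last critical point in its orbit, we may suppose that $\f^j(z_0)\notin\cc$ for all $j\ge1$.

\paragraph{Step 2.} {\em Inverse branches from $z_0$ to $y$.}
The iterates of $0$ under the decreasing map $x\mapsto\sqrt{a_0-x}$ stay positive. They converge to $x_*$, because the two points of period two of $q$ have product $1-a_0<0$. So they enter $(x_*-\e_1,x_*+\e_1)$ after a number of steps independent of $\al$. Consequently, on a small disc $D$ around $z_0$ there is a chain of inverse branches of $\f$ that ends inside $U$ and stays away from $\cc$. We take $D$ disjoint from its images along this chain, from $U$, and from the points $\f^j(z_0)$, $1\le j\le k$.

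Join the last image of $D$ to $\f^j(y)$ by a path of bounded length in $U$, and lift it $j$ times along the orbit of $y$. Since $j$ is arbitrary and the lifts contract, we conclude the following. For every neighbourhood $O$ of $y$ there are $N\ge1$ and a continuous map $\Theta:D\to O$ such that, for all $z\in D$,
$$
\f^N(\Theta(z))=z\quad\text{and}\quad\f^i(\Theta(z))\notin D\ \text{ for }0\le i<N .
$$

\paragraph{Step 3.} {\em Closing the orbit.}
Fix a smooth function $h$ supported in $D$ and equal to $1$ near $z_0$, and put $\psi_t=\f+(0,th)$. The map
$$
\Psi:\cc\times\RR\to M,\qquad\Psi(z,t)=\f^{k-1}\big(\f(z)+(0,t)\big),
$$
is defined near $(z_0,0)$. It is a local diffeomorphism there, because $\f(\cc)$ is transverse to the vertical direction and the orbit of $\f(z_0)$ avoids $\cc$. Take a closed arc $J\subset\cc$ around $z_0$, and $\e>0$, so small that:
\begin{itemize}
\item $h=1$ near $J$;
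\item $\Psi$ maps $J\times[-\e,\e]$ homeomorphically onto a neighbourhood $O$ of $y$;
\item $\f^i(\f(z)+(0,t))\notin D$ for $0\le i<k$ and $(z,t)\in J\times[-\e,\e]$.
\end{itemize}
Let $\Theta$ be given by Step 2. The first component of $\Psi^{-1}\circ\Theta$ maps $J$ continuously into itself, and so it has a fixed point $z$. Thus $\Psi(z,t)=\Theta(z)$ for some $|t|\le\e$. The point $z$ is critical for $\psi_t$, and $\psi_t^{k+N}(z)=z$. Since $\e$ is arbitrarily small and $h$ is fixed, the proposition is proved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.B}]
Let $\f\in\cn$ be $C^\infty$, with a critical point $z_0$ of period $r$. Put $F=\f^r$ and $A=\sup\|DF\|\ge15$. Let $B_n$ be the disc of radius $A^{-2n}$ around $z_0$, and let $E_n=F^n(B_n)$. The first $n$ iterates of $B_n$ under $F$ stay within distance $A^{-n}$ of $z_0$, where $|\det DF|\le CA^{-n}$. Since $z_0$ is interior to $W$, we can use (\ref{e.lower}) to conclude that, for all large $n$,
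\begin{equation}\label{e.spike}
m(E_n)\le(CA^{-n})^n\le e^{-n^2}\quad\text{and}\quad\mu_\f(E_n)\ge\mu_\f(B_n)\ge cA^{-4n}.
\end{equation}
If $\rho_\f\in L^p$ with $p>1$, then $\mu_\f(E_n)\le Cm(E_n)^{1-1/p}$, which contradicts (\ref{e.spike}). This proves item 2.

For item 1, let $\Omega(\e)=\max_{|w|\le\e}\|\rho_\f(\cdot-w)-\rho_\f\|_1$. The average of the translates $\rho_\f(\cdot-w)$ over $|w|\le\e$ is bounded by $\e^{-2}$. So
$$
\mu_\f(E_n)\le\Omega(\e)+\e^{-2}m(E_n).
$$
Taking $n=\lceil2\sqrt{\log(1/\e)}\,\rceil$ and using (\ref{e.spike}), we get $\Omega(\e)\ge\exp(-C\sqrt{\log(1/\e)})$ for all small $\e$. For small $w\in\RR^2$ the map $T_w(z)=z+\chi(z)w$ is a diffeomorphism of $M$. The map $\psi=T_w\circ\f\circ T_w^{-1}$ satisfies $\|\psi-\f\|_{C^3}\le C|w|$ and $\rho_\psi=\rho_\f(\cdot-w)$. Item 1 follows.

For item 3, take a large $j$ and let $n=\lceil C_6\sqrt j\,\rceil$, so that $j\ge rn$. If $C_6$ is large, then $E=\f^j(B_n)$ has area at most $C^je^{-n^2}\le e^{-n^2/2}$. In particular, $\mu_\f(E)\le1/2$. Let $0\le v\le1$ be supported in $B_n$ and equal to $1$ on the concentric disc of half the radius, with $\|v\|_{C^1}\le CA^{2n}$. Then
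$$
\Cor_j(v,\mathbf 1_E)=\big(1-\mu_\f(E)\big)\int v\,d\mu_\f\ge cA^{-4n}\ge e^{-C\sqrt j}\,\|v\|_{C^1}.
$$

Finally, for each integer $j\ge1$ consider the sets
$$
\big\{\f:\|\rho_\f\|_{1+1/j}\le j\big\},\qquad
\big\{\f:\|\rho_\psi-\rho_\f\|_1\le j\,\|\psi-\f\|_{C^3}^{1/j}\text{ for all }\psi\in\cn\big\}.
$$
They are closed in $\cn$, by Theorem~\ref{t.A} and Fatou's lemma. They have empty interior, by items 1 and 2. The complement of their union is the required residual set.
\end{proof}

\end{document}
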